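\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{note}{Note}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{question}{Question}

\DeclareMathOperator{\rep}{Rep}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cJ}{\mathcal{J}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cS}{\mathcal{S}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fh}{\mathfrak{h}}\newcommand{\ft}{\mathfrak{t}}
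\newcommand{\rev}{\mathrm{rev}}\newcommand{\one}{\mathbf{1}}\newcommand{\KK}{\mathbb{K}}

\title{Elementary factors of coset and orbifold models \\ and the center of the Haagerup category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\footnotesize
\noindent Let $\cZ$ be the Drinfeld center of an even part of the Haagerup, Asaeda--Haagerup or extended Haagerup subfactor. We prove that $\cZ$ does not arise from Chern--Simons theory with any compact gauge group, from any coset model $G/H$, or from these by repeated products, finite orbifolds, simple current extensions and mirror extensions. This confirms an expectation of Hong, Rowell and Wang and gives unitary counterexamples to the Moore--Seiberg conjecture in its original form. The proof shows that these constructions create no new simple factors of non-integer dimension. For cosets this rests on a second result: the double commutant of a WZW submodel of a WZW model is again a WZW model. If arbitrary conformal extensions are allowed as well, we reduce the question to the exceptional quantum subgroups of a single category $\cC(\fg,k)$.
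\end{abstract}

\section{Introduction}

A compact connected Lie group $G$ and a positive level determine a rational vertex operator algebra $V(G)$, the chiral WZW model, and further rational theories are made from these by cosets and finite orbifolds. Moore and Seiberg \cite{MS} conjectured that every rational theory is described by Chern--Simons theory with a compact, possibly disconnected, gauge group. Hong, Rowell and Wang \cite{HRW} proposed two unitary counterexamples, the centers of the even parts of the $E_6$ and Haagerup subfactors. They ruled out finite groups, tori, quantum group categories and their products, and gave evidence, but no proof, against cosets and orbifolds. The remaining cases matter: Bischoff \cite{Bis} later realized the first candidate as a simple current extension of a product of two WZW models. Theorem \ref{th:exotic} settles them for the Haagerup center, and also for the centers coming from the Asaeda--Haagerup \cite{AH} and extended Haagerup \cite{BMPS} subfactors. Whether these categories are exotic has also been examined in \cite{EG,MoSn}. Haagerup vertex operator algebras are the subject of the recent preprints \cite{Arh,DJX}, which we do not use.

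Our starting point is Schopieray's prime decomposition of the categories of local modules $\cC(\fg,k)_R^0$ of Type D \cite{Sch}. There, M\"uger's factorization theorem and Sawin's classification reduce questions about subcategories to a numerical test on one small object, the short dominant root. The simple factors found in this way then serve as invariants of Witt classes. Drinfeld centers are Witt trivial, so we need a different invariant. We show that the same simple factors can be followed through gauging and the coset construction, much as the simple sections of a finite group can be followed through extensions. Theorem \ref{th:main} says that the constructions above produce only factors already present in some $\cC(\fg,k)$. A test on the short dominant root then excludes the three centers.

Cosets are the main difficulty. The module category of the commutant of $V(H)$ in $V(G)$ is governed by the \emph{double} commutant of $V(H)$, which categorical treatments such as \cite{FFRS,DRX} take as given. It can be an exceptional extension of $V(H)$ \cite{PSW}, and exceptional extensions are not classified. Theorem \ref{th:double} avoids the classification by showing that the double commutant is always the WZW model of an explicit intermediate subgroup. This holds at every level, and in particular for the maverick cosets of \cite{DJ,PSW}.

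Two stronger statements are not proved here. The first would allow arbitrary conformal extensions at every step. Theorem \ref{th:all} shows that such a construction of the Haagerup center requires a new exceptional quantum subgroup of one $\cC(\fg,k)$ with $13\mid k+h^\vee$, but we do not exclude this in all ranks. The second concerns the version of the Moore--Seiberg conjecture for unitary Witt classes \cite{DMNO,Atlas}, on which Drinfeld centers have no bearing.

Section \ref{sec:pre} fixes notation and lists the results we quote. Theorems \ref{th:main} and \ref{th:double} are proved in Section \ref{sec:factors} and applied to the three centers in Section \ref{sec:exotic}. Section \ref{sec:quest} records what remains open.

\section{Preliminaries}\label{sec:pre}

\subsection{Braided fusion categories}

All fusion categories are over $\mathbb{C}$ and pseudounitary, $\dim$ is Frobenius--Perron dimension, and subcategory means fusion subcategory. The \emph{dimension field} $\KK(\cB)$ is generated by the dimensions of the objects of $\cB$. We call $\cB$ \emph{weakly integral} if $\dim(\cB)\in\mathbb{Z}$; this property passes to subcategories \cite[Proposition 8.27]{ENO}. We call $\cB$ \emph{simple} if its only subcategories are $\mathrm{Vec}$ and $\cB$. The \emph{image} of a tensor functor is the subcategory generated by its values, and the functor is \emph{surjective} if this is the whole target.

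For $\cB$ braided, $\cK'$ denotes the centralizer in $\cB$ of a subcategory $\cK$, and $Z_2(\cK):=\cK\cap\cK'$. We use the following facts from \cite{Mug} and \cite[Section 3]{DGNO}. Any two subcategories satisfy
\begin{equation}\label{eq:dim}
\frac{\dim(\cK\cap\cL')}{\dim(\cK)}=\frac{\dim(\cL\cap\cK')}{\dim(\cL)}.
\end{equation}
If $\cB$ is nondegenerate, then $\cK''=\cK$ and $\dim(\cK)\dim(\cK')=\dim(\cB)$. If $\cK$ is nondegenerate, then $\cB\simeq\cK\boxtimes\cK'$.

\subsection{Local modules and gauging}\label{sec:local}

References for this subsection are \cite[Section 3]{DMNO}, \cite[Section 3]{DNO} and \cite[Section 4]{DGNO}. Let $A\in\cC$ be a connected \'etale algebra, with category of local modules $\cC_A^0$. A module $M$ has dimension $\dim(M)/\dim(A)$, so $\KK(\cC_A^0)\subset\KK(\cC)$. If $\cC$ is nondegenerate then so is $\cC_A^0$, and its dimension is $\dim(\cC)/\dim(A)^2$. The largest subobject $A\cap\cK$ of $A$ lying in a subcategory $\cK$ is an \'etale subalgebra, and for any \'etale subalgebra $A_1$ we have $\cC_A^0\simeq(\cC_{A_1}^0)_A^0$. On objects $X$ which centralize $A$, the free module functor $X\mapsto X\otimes A$ is a braided functor to $\cC_A^0$. A local module $M$ centralizes $X\otimes A$ exactly when its underlying object centralizes $X$, because $(X\otimes A)\otimes_AM\cong X\otimes M$.

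Let $\cT=\rep(G)\subset\cC$ be Tannakian with regular algebra $R$. The de-equivariantization $\cC_G=\cC_R$ is $G$-graded and carries a $G$-action. Its trivial component is $(\cT')_G=\cC_R^0$, and we call $\cC$ a \emph{gauging} of $\cC_R^0$. The functor $\cC\to\cC_G$ sends a simple object to a multiple of the sum over one $G$-orbit of simple objects. The preimage of a $G$-stable subcategory $\cQ$ is its equivariantization $\cQ^G$. In particular the preimages of $\mathrm{Vec}$ and $\cC_R^0$ are $\cT$ and $\cT'$.

Write $\widetilde{\cB}$ for the de-equivariantization of $\cB$ by the largest Tannakian subcategory of $Z_2(\cB)$. A surjective braided functor $\cB\to\cQ$ is the free module functor of a connected \'etale algebra in $Z_2(\cB)$, and every such algebra embeds in the regular algebra of that Tannakian subcategory. Therefore $\cB\to\widetilde{\cB}$ factors through a surjective braided functor $\cQ\to\widetilde{\cB}$. In particular, braided functors out of a nondegenerate category are fully faithful.

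\subsection{Categories from Lie theory}\label{sec:lie}

Let $\cC(\fg,k)$ be the modular category of a simple Lie algebra $\fg$ at level $k\in\mathbb{Z}_{\geq1}$. Put $\kappa:=k+h^\vee$ and let $m\in\{1,2,3\}$ be the lacing number. With long roots of square length $2$, the dimension of the simple object $\lambda$ is the value of the Weyl character $\chi_\lambda$ at
\begin{equation}\label{eq:t}
t:=\exp(2\pi i\rho/\kappa).
\end{equation}
It lies in $\mathbb{Q}(e^{\pi i/m\kappa})$. The category $\cC(\fg,k)$ is graded by the weight lattice modulo the root lattice $Q$, and we write $\cC(\fg,k)_Q$ for the trivial component. At level $1$ in the simply-laced types, and at levels $1$ and $2$ in Types $B$ and $D$, the category is weakly integral.

We use Sawin's theorem \cite[Theorem 1]{Saw} in the following form. Unless $k=2$ and $\fg$ has Type $B$, $D$, $E_7$ or $E_8$, every subcategory of $\cC(\fg,k)$ is pointed or contains $\cC(\fg,k)_Q$.

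\begin{definition}\label{def:cs}
Let $\cD$ be a $\boxtimes$-product of a pointed nondegenerate category and finitely many categories $\cC(\fg,k)$ and $\cC(\fg,k)^\rev$. Let $R\in\cD$ be of Type D, that is, the regular algebra of a pointed Tannakian subcategory. A \emph{Chern--Simons category} is any nondegenerate gauging of such a $\cD_R^0$.
\end{definition}

The categories $\cD_R^0$ account for connected gauge groups with levels of either sign. The theory of a disconnected group is obtained from that of its identity component by gauging the group of components \cite{MS}. Definition \ref{def:cs} admits every gauging, so it does not matter which ones come from a compact group.

\subsection{WZW models, cosets and orbifolds}\label{sec:voa}

In this paper a vertex operator algebra $V$ is called \emph{rational} if it is simple, self-dual, of CFT type and $C_2$-cofinite, its module category $\rep(V)$ is semisimple, and its simple modules other than $V$ have positive lowest weight. Then $\rep(V)$ is modular \cite{Hua} and pseudounitary \cite{DLN}. Tensor products correspond to $\boxtimes$-products. A rational conformal extension of $V$ is a connected \'etale algebra $A\in\rep(V)$, and its module category is $\rep(V)_A^0$ \cite{HKL,CKM}. If $F$ is a finite group of automorphisms and both $V$ and $V^F$ are rational, then $\rep(V^F)$ is a gauging of $\rep(V)$ \cite{McR}. We write $U^c$ for the commutant of a subalgebra $U\subset V$.

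Let $G$ be a compact connected Lie group with complexified Lie algebra $\fg$, which need not be simple. Let $\Gamma$ be the cocharacter lattice of a maximal torus, $\ft\subset\fg$ its real span, and $Q^\vee\subset\Gamma$ the coroot lattice. A \emph{positive level} is an invariant form $(\cdot,\cdot)$ on $\fg$ which is even and positive definite on $\Gamma$. It identifies $\ft$ with $\ft^*$ and defines the affine algebra $\hat{\fg}$ by $[a_m,b_n]=[a,b]_{m+n}+m(a,b)\delta_{m+n,0}$.

For $x\in\Gamma$ let $L^{(x)}$ be the simple vacuum module of $\hat{\fg}$ twisted by spectral flow along $x$. It is unitary and depends only on $x+Q^\vee$. The vacuum becomes a vector $v_x$ of $\ft$-weight $x$ and $L_0$-eigenvalue $(x,x)/2$, and $v_x$ spans this weight space of $L^{(x)}$. The \emph{WZW model} is
\[
V(G):=\bigoplus_{x\in\Gamma/Q^\vee}L^{(x)};
\]
see \cite{Hen}. It is a simple current extension of a product of affine and lattice vertex operator algebras, so $\rep(V(G))$ is a Chern--Simons category. The $v_y$ with $y\in x+Q^\vee$ are the extremal vectors of $L^{(x)}$. Hence, by \cite[Proposition 11.3]{Kac}, each $(\ft,L_0)$-weight $(\nu,\Delta)$ of $L^{(x)}$ satisfies
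\begin{equation}\label{eq:hull}
\nu=\sum_js_jy_j,\qquad\Delta\geq\sum_js_j\frac{(y_j,y_j)}{2}
\end{equation}
for finitely many $y_j\in x+Q^\vee$ and $s_j>0$ with $\sum_js_j=1$. The inequality allows for the modes of the center of $\fg$.

A closed connected subgroup $H\subset G$, with the restricted level, gives a subalgebra $V(H)\subset V(G)$. Its commutant is the \emph{coset model} $G/H$ \cite{GKO}.

\section{Elementary factors of coset and orbifold models}\label{sec:factors}

\begin{definition}
A braided fusion category $\cS$ is \emph{elementary} if it is nondegenerate, simple, and not weakly integral. A braided fusion category $\cB$ \emph{involves} $\cS$ if some subcategory $\cP\subset\cB$ has a surjective braided functor onto a category containing $\cS$. A minimal such $\cP$ is an \emph{$\cS$-component} of $\cB$. We say $\cB$ has \emph{Lie type} if each elementary category it involves is involved in some $\cC(\fg,k)$ or $\cC(\fg,k)^\rev$.
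\end{definition}

By Section \ref{sec:local}, the condition on $\cP$ is equivalent to $\cS\subset\widetilde{\cP}$. It follows that $\KK(\cS)\subset\KK(\cB)$, and that a weakly integral category involves no elementary category.

\begin{example}
Put $\cS:=\cC(\mathfrak{sl}_2,5)_{Q}^\rev$. By \cite{Sch}, $\cC(\mathfrak{so}_5,4)_R^0\simeq\cS\boxtimes\cS$ for the nontrivial algebra $R$ of Type D. So $\cC(\mathfrak{so}_5,4)$ involves $\cS$, although by Sawin's theorem it does not contain $\cS$.
\end{example}

\begin{theorem}\label{th:main}
Every Chern--Simons category has Lie type. So does $\rep(V)$ for every $V$ in the smallest class $\mathfrak{V}$ of rational vertex operator algebras which contains all WZW models and all rational coset models $G/H$, and which is closed under the following operations whenever the result is rational:
\begin{itemize}
\item[(a)] forming tensor products and passing to tensor factors;
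\item[(b)] passing from $V$ to $V^F$, or from $V^F$ to $V$, for a finite group $F$;
\item[(c)] passing from $U\subset V$, with $U,V\in\mathfrak{V}$ and $U^{cc}=U$, to $U^c$;
\item[(d)] in the situation of (c), passing from a conformal extension $U^e\in\mathfrak{V}$ of $U$ to the mirror extension \cite{Xu,Lin} of $U^c$.
\end{itemize}
\end{theorem}

Operation (b) includes all simple current extensions. No condition is imposed on the pair $H\subset G$. The proof occupies the rest of this section.

\subsection{Components}

Fix an elementary category $\cS$. The next two lemmas are modelled on the theory of components of a finite group. Related invariants are the core of \cite{DGNO} and the decompositions of \cite{DNO}.

\begin{lemma}\label{lem:sub}
If $\cS\subset\cB$, then every subcategory $\cK\subset\cB$ contains or centralizes $\cS$. In particular, distinct elementary subcategories of $\cB$ generate their $\boxtimes$-product.
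\end{lemma}

\begin{proof}
We have $\cB\simeq\cS\boxtimes\cS'$. If $\cK\not\subset\cS'$, it has a simple object $X\boxtimes Y$ with $X\neq\one$, and so $X\otimes X^*\in\cK\cap\cS$. As $\cS$ is simple and not pointed, $X$ is not invertible. Thus $\cK\cap\cS$ is nontrivial and equals $\cS$.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $\cP$ be an $\cS$-component of $\cB$ and let $\cT=\rep(G)$ be the largest Tannakian subcategory of $Z_2(\cP)$.
\begin{itemize}
\item[(a)] $\widetilde{\cP}\simeq\cS^{\boxtimes n}$ for some $n\geq1$, and every proper subcategory of $\cP$ lies in $\cT$.
\item[(b)] Every subcategory $\cK\subset\cB$ contains or centralizes $\cP$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:sub}, the $G$-translates of $\cS\subset\widetilde{\cP}$ generate a $G$-stable subcategory $\cQ\simeq\cS^{\boxtimes n}$. As $\cQ^G\subset\cP$ surjects onto $\cQ$, minimality gives $\cQ=\widetilde{\cP}$. A subcategory $\cL\subset\cP$ not contained in $\cT$ has nontrivial image in the nondegenerate category $\cQ$. This image cannot centralize all $n$ factors, so it contains one. By minimality $\cL=\cP$.

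(b) Consider the image of $\cK\cap\cT'$ in $(\cT')_G\supset\cQ$. Suppose first that it contains a factor of $\cQ$. Then some simple $X\in\cK\cap\cT'$ maps to an object with a nontrivial simple summand in $\cQ$. Since $\cQ$ is $G$-stable, $X$ lies in $\cQ^G=\cP$ but not in $\cT$. By (a), $\cK\cap\cP=\cP$.

Otherwise the image centralizes $\cQ$, by Lemma \ref{lem:sub}. The functor $\cT'\to(\cT')_G$ is braided and faithful, so $\cK\cap\cT'=\cK\cap\cP'$. Two applications of (\ref{eq:dim}) give
\[
\frac{\dim(\cP\cap\cK')}{\dim(\cP)}=\frac{\dim(\cK\cap\cT')}{\dim(\cK)}=\frac{\dim(\cT\cap\cK')}{\dim(\cT)}.
\]
Since $\dim(\cP)>\dim(\cT)$, the subcategory $\cP\cap\cK'$ is not contained in $\cT$. By (a) it equals $\cP$.
\end{proof}

\begin{lemma}\label{lem:ops}\leavevmode
\begin{itemize}
\item[(a)] If $\cB\to\cQ$ is a surjective braided functor, then $\cB$ involves $\cS$ if and only if $\cQ$ does.
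\item[(b)] $\cB_1\boxtimes\cB_2$ involves $\cS$ if and only if $\cB_1$ or $\cB_2$ does.
\item[(c)] A gauging $\cC$ of $\cC_R^0$ involves $\cS$ if and only if $\cC_R^0$ does.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $\cP$ is an $\cS$-component of $\cB$, its image in $\cQ$ surjects onto $\widetilde{\cP}$, so $\cQ$ involves $\cS$.

Conversely, suppose $\cQ$ involves $\cS$. By what we just proved, so does $\widetilde{\cB}=\cB_G$. Let $\cP$ be an $\cS$-component of $\cB_G$ and let $\cJ$ be generated by its $G$-translates. These are all $\cS$-components, so distinct translates centralize one another by Lemma \ref{lem:comp}(b). The largest Tannakian subcategory of $Z_2(\cP)$ therefore lies in $Z_2(\cJ)$. De-equivariantizing by it gives a surjective braided functor from $\cJ$ onto a category containing $\widetilde{\cP}\supset\cS$. Now precompose with $\cJ^G\to\cJ$, where $\cJ^G\subset\cB$.

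(b) A component contained in neither factor would centralize both. It would then be symmetric and hence integral, which is impossible. The converse is clear.

(c) Let $\cT\subset\cC$ be the Tannakian subcategory with regular algebra $R$. A component of $\cC$ cannot lie in $\cT$, so it lies in $\cT'$. Apply (a) to $\cT'\to\cC_R^0$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $\cA$ and $\cB$ be nondegenerate, let $E\in\cA\boxtimes\cB$ be a connected \'etale algebra with $E\cap\cA=E\cap\cB=\one$, and put $\cV:=(\cA\boxtimes\cB)_E^0$.
\begin{itemize}
\item[(a)] If $\cB$ involves $\cS$, then $\cA^\rev$ or $\cV$ does.
\item[(b)] If $\cV$ involves $\cS$, then $\cA$ or $\cB$ does.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[Theorem 3.6]{DNO} there are subcategories $\cA_1\subset\cA$ and $\cB_1\subset\cB$ and a braided equivalence $\phi:\cA_1^\rev\to\cB_1$ such that $E\cong\bigoplus_XX^*\boxtimes\phi(X)$, summed over the simple objects of $\cA_1$. The subcategories $\cA_1'\subset\cA$ and $\cB_1'\subset\cB$ centralize $E$. The free module functor embeds each of them in $\cV$, because $E$ meets each factor trivially. The two images centralize one another, and
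\[
\dim(\cA_1')\dim(\cB_1')=\frac{\dim(\cA)\dim(\cB)}{\dim(\cA_1)^2}=\dim(\cV).
\]
So each is the centralizer of the other in $\cV$. By Lemma \ref{lem:comp}(b), a component of $\cB$ lies in $\cB_1\simeq\cA_1^\rev$ or in $\cB_1'\subset\cV$, and a component of $\cV$ lies in $\cA_1'$ or in $\cB_1'$.
\end{proof}

\begin{lemma}\label{lem:inside}
Let $\cC$ be nondegenerate and let $A$ be a connected \'etale algebra in a subcategory $\cN\subset\cC$. If $\cC_A^0$ involves $\cS$, then $\cN_A^0$ or $\cN'$ does.
\end{lemma}

\begin{proof}
Let $\cL\subset\cC_A^0$ be the image of $\cN'$ under the free module functor. Its centralizer consists of the local modules whose underlying object lies in $\cN''=\cN$, so it is $\cN_A^0$. Apply Lemmas \ref{lem:comp}(b) and \ref{lem:ops}(a).
\end{proof}

\subsection{Double commutants in WZW models}

Let $H\subset G$ be closed and connected, with complexified Lie algebra $\fh$. Write $\fh=\bigoplus_i\fh_i$ as the sum of its center and its simple ideals. Let $C_i$ be the Casimir operator of $\fh_i$ for the form $(\cdot,\cdot)$, and let $2\eta_i\geq0$ be its eigenvalue on $\fh_i$. Let $L_n^{\fh}$ be the Sugawara operators of $\fh$.

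The operators $K_n:=L_n-L_n^{\fh}$ form a unitary positive energy representation of the Virasoro algebra commuting with $\hat{\fh}$ \cite{GKO}. The commutant of $V(H)$ is the commutant of the currents $\fh$, and $V(H)^{cc}=\ker K_{-1}$ \cite[Section 5]{FZ}. We have $K_0\geq0$ and
\[
\|K_{-1}w\|^2=\|K_1w\|^2+2\langle w,K_0w\rangle.
\]
Therefore $V(H)^{cc}=\ker K_0$, and $K_1$ and $K_{-1}$ both vanish on this space.

Regard $\fg$ as a subspace of weight one in $V(G)$. Then $K_0$ preserves $\fg$. It is zero on $\fh$, and on $\fh^\perp$ it acts by
\begin{equation}\label{eq:K0}
1-\sum_i\frac{C_i}{2(1+\eta_i)}.
\end{equation}
Define $\bar{\fh}:=\fg\cap\ker K_0$.

\begin{example}
Let $H=SU(2)$ act irreducibly on $\mathbb{C}^4$ and let $G=SU(4)$ at level $1$, so that $H$ has level $10$. Then $\fh^\perp$ is the sum of the representations of dimensions $5$ and $7$, on which (\ref{eq:K0}) equals $1/2$ and $0$. Hence $\bar{\fh}=\mathfrak{sp}_4$, and the double commutant contains the exceptional extension of Type $E_6$, as was observed in \cite{PSW}.
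\end{example}

\begin{theorem}\label{th:double}
The space $\bar{\fh}$ is the complexified Lie algebra of a closed connected subgroup $\bar{H}$ with $H\subset\bar{H}\subset G$, and $V(H)^{cc}=V(\bar{H})$.
\end{theorem}

\begin{proof}
Put $\Omega:=V(H)^{cc}$. This is a vertex subalgebra, so $\bar{\fh}=\fg\cap\Omega$ is a Lie subalgebra. By (\ref{eq:K0}) it is the complexification of a subalgebra of the Lie algebra of $G$. If $y\in\bar{\fh}$ commutes with $\fh$, then $K_0$ acts as the identity on the component of $y$ in $\fh^\perp$, so $y\in\fh$. The center of $\bar{\fh}$ is therefore the Lie algebra of the centralizer of $\bar{\fh}$ in $H$, which is a closed subgroup. Connected semisimple subgroups of $G$ are closed as well, so $\bar{H}$ is closed.

Since $\fh\subset\bar{\fh}\subset\Omega$, the currents $\fh$ and $\bar{\fh}$ have the same commutant. We may thus replace $H$ by $\bar{H}$ and assume $\fg\cap\Omega=\fh$. We must prove $\Omega\subset V(H)$. Choose $\ft$ so that $\ft_H:=\ft\cap\fh$ comes from a maximal torus of $H$, and let $\pi:\ft\to\ft_H$ be the orthogonal projection.

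We claim that if $x\in\Gamma$ and $v_x\in\Omega$, then $x\in\ft_H$. For $a\in\fg$ and $n\geq1$ we have $K_na=0$, so the commutator formula for vertex operators reads
\[
[K_m,a_n]=(K_{-1}a)_{(m+n+1)}+(m+1)(K_0a)_{m+n}.
\]
In particular $[K_0,a_0]-[K_{-1},a_1]=(K_0a)_0$. Put $a=x$ and take the expectation value in $v_x$. The left side contributes zero, as $K_0$ and $K_{\pm1}$ kill $v_x$. The right side contributes $(x,K_0x)\|v_x\|^2$. Since $K_0$ is positive semidefinite, $K_0x=0$. Thus $x\in\fg\cap\Omega=\fh$, proving the claim.

Now choose positive roots for $\fh$, with Weyl vectors $\rho_i$, and define a strictly convex function on $\ft_H$ by
\[
q(\mu):=\sum_i\frac{(\mu_i,\mu_i+2\rho_i)}{2(1+\eta_i)},
\]
where $\mu_i$ is the component of $\mu$ in $\fh_i$. Let $E$ be the operator which acts on the $(\ft,L_0)$-weight space $(\nu,\Delta)$ by the scalar $E(\nu,\Delta):=\Delta-q(\pi\nu)$. Writing $L_0^{\fh}$ with the raising operators on the right gives
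\begin{equation}\label{eq:E}
E=K_0+\sum_\gamma c_\gamma X_\gamma^*X_\gamma,\qquad c_\gamma>0,
\end{equation}
where the $X_\gamma$ form a basis of the positive part of $\hat{\fh}$. So $E(\nu,\Delta)\geq0$ for every weight of $V(G)$, and $\ker E$ is exactly the span of the $\hat{\fh}$-highest weight vectors in $\Omega$.

Let $(\nu,\Delta)$ be a weight of a summand $L^{(y)}$ of $V(G)$ with $E(\nu,\Delta)=0$, and write it as in (\ref{eq:hull}). Then
\[
0=E(\nu,\Delta)\geq\sum_js_jE\big(y_j,\tfrac12(y_j,y_j)\big)+\Big(\sum_js_jq(\pi y_j)-q(\pi\nu)\Big).
\]
Both terms on the right are nonnegative, so both vanish. From the first and (\ref{eq:E}) we get $v_{y_j}\in\Omega$, hence $y_j\in\ft_H$ by the claim. From the second and strict convexity we get $\pi y_j=\pi\nu$. So all the $y_j$ equal one element $x\in\Gamma\cap\ft_H$, and $(\nu,\Delta)=(x,(x,x)/2)$. This weight space of $L^{(y)}$ is spanned by $v_x$.

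The group $\Gamma\cap\ft_H$ is the cocharacter lattice of $H$, so $v_x\in V(H)$. Thus $\ker E\subset V(H)$. The unitary $\hat{\fh}$-module $\Omega$ is generated by its highest weight vectors, and so $\Omega\subset V(H)$.
\end{proof}

\begin{note}
The kernel of $K_0$ was studied by Kac and Wakimoto \cite{KW}. The idea of reading off extremal vectors from the case of equality in a Casimir inequality goes back to Kostant \cite{Kos}. Theorem \ref{th:double} is classical when $H$ is a maximal torus.
\end{note}

\subsection{Proof of Theorem \ref{th:main}}

Pointed categories involve no elementary category, so they have Lie type. By Lemma \ref{lem:ops}(b),(c), every Chern--Simons category has Lie type, and in particular $\rep(V(G))$ does. The same lemma shows that operations (a) and (b) preserve Lie type.

In (c), put $\cA:=\rep(U)$ and $\cB:=\rep(U^c)$. Then $V$ is a connected \'etale algebra in $\cA\boxtimes\cB$. It meets both factors trivially because $U$ and $U^c$ are each other's commutants. By Lemma \ref{lem:glue}(a), $\cB$ has Lie type.

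In (d), keep the notation of the proof of Lemma \ref{lem:glue}. The mirror extension is defined when $U^e$ is an algebra in $\cA_1$, and it is the algebra $A:=\phi(U^e)\in\cB_1$. By Lemma \ref{lem:inside}, an elementary category involved in $\cB_A^0$ is involved in $(\cB_1)_A^0\subset\rep(U^e)^\rev$ or in $\cB_1'\subset\rep(V)$. So $\cB_A^0$ has Lie type.

Finally, by Theorem \ref{th:double} the coset model $G/H$ is the commutant of the WZW model $V(\bar{H})$, which is its own double commutant in $V(G)$. Rational coset models are therefore obtained from WZW models by operation (c). \qed

\section{Three exotic centers}\label{sec:exotic}

\subsection{Elementary factors of $\cC(\fg,k)$}

As in \cite{Sch}, the decisive object is the short dominant root $\beta$. The dimension fields of the categories $\cC(\fg,k)$ were computed by Gannon and Schopieray \cite{GS}. We include a proof of the part we need.

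\begin{lemma}\label{lem:field}
Suppose $\cC(\fg,k)$ is not weakly integral, $\kappa$ has a prime factor $p\geq13$, and $(\fg,k)\neq(F_4,4)$. Then $\cos(2\pi/\kappa)\in\KK(\cC(\fg,k)_Q)$.
\end{lemma}

\begin{proof}
Put $\KK:=\KK(\cC(\fg,k)_Q)$ and $z:=e^{2\pi i/m\kappa}$. On representations of the adjoint group, the eigenvalues of the element $t$ of (\ref{eq:t}) are powers of $z$. By the Weyl character formula, for each dominant $\lambda\in Q$ the value $\chi_\lambda(t)$ is zero or, up to sign, the dimension of a simple object of $\cC(\fg,k)_Q$. So every virtual character of the adjoint group takes a value in $\KK$ at $t$. This applies to $g\mapsto\mathrm{tr}(g^n|W)$ for every representation $W$ of that group and every $n$.

Suppose the automorphism $z\mapsto z^\ell$ fixes $\KK$. Then the multiplicity $\mu(j)$ of $z^j$ as an eigenvalue of $t$ on $W$ satisfies $\mu(\ell j)=\mu(j)$. It suffices to deduce $\ell\equiv\pm1\pmod\kappa$. We take $W$ of highest weight $\beta$, except in Type $C$.

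\paragraph{Types $A$, $D$, $E$.} Let $r$ be the rank and $h$ the Coxeter number. Each exponent $e$ of $\fg$ contributes the eigenvalues $z^j$ with $|j|\leq e$. Using the symmetry $e\mapsto h-e$ we find, for $0<j<\kappa$,
\[
\mu(j)=\#\{e:e\geq j\}+\#\{e:e\geq\kappa-j\}=r-\#\{e:j-k<e<j\}.
\]
Thus $\mu(1)=r$. Since $1$ and $h-1$ are exponents, $\mu(j)=r$ with $2\leq j\leq\kappa-2$ requires two consecutive exponents differing by at least $k$. The largest such difference is at most $1,2,3,4,6$ in Types $A,D,E_6,E_7,E_8$. After discarding the weakly integral cases of Section \ref{sec:lie}, we are left with $\kappa\in\{14,15\}$ for $E_6$, with $20\leq\kappa\leq22$ for $E_7$, and with $32\leq\kappa\leq36$ for $E_8$. Only $\kappa=34$ has a prime factor $p\geq13$. The group $(\mathbb{Z}/34)^\times/\{\pm1\}$ is cyclic of order $8$, so each nontrivial subgroup contains its involution $13$. But $\mu(13)=7\neq\mu(1)$.

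\paragraph{Type $B_n$, $n\geq2$.} Here $k\geq3$ and $\kappa=k+2n-1$. The eigenvalues other than $1$ are the $z^j$ with $j\in I:=\{\pm1,\pm3,\dots,\pm(2n-1)\}\subset\mathbb{Z}/2\kappa$. From $\ell I=I$ we get $|I\cap(I+2\ell)|=|I\cap(I+2)|=2n-1$. For $1\leq d\leq\kappa/2$,
\[
|I\cap(I+2d)|=\max\{2n-d,\,2n+1-k,\,0\},
\]
which equals $2n-1$ only for $d=1$.

\paragraph{Type $C_n$, $n\geq3$.} Here $\kappa=k+n+1$. Let $W$ be the tensor square of the defining representation. Then $\mu(d)=|J\cap(J+d)|$ with $J:=\{\pm1,\dots,\pm n\}\subset\mathbb{Z}/2\kappa$. For $1\leq d\leq\kappa$,
\[
\mu(d)=\max\{2n+1-d,\,2n-2k,\,0\}-\begin{cases}2&\text{if }d\leq n,\\0&\text{if }d>n.\end{cases}
\]
So $\mu(d)=\mu(1)=2n-2$ with $d>1$ forces $k=1$ and $d\in\{\kappa-1,\kappa\}$. Only $\kappa-1$ can be a unit.

\paragraph{Type $F_4$.} The eigenvalues other than $1$ are $z^{\pm j}$ for $j=1,1,2,3,4,5,5,6,7,9,10,11$. As $2\kappa\geq26$, those of multiplicity two are $z^{\pm1}$ and $z^{\pm5}$. If $\ell\not\equiv\pm1$, then $\ell\equiv\pm5$ and $25\equiv\pm1\pmod{2\kappa}$. This gives $\kappa=13$, the excluded case.

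\paragraph{Type $G_2$.} The eigenvalues other than $1$ are $z^{\pm1},z^{\pm4},z^{\pm5}$. If $\ell\not\equiv\pm1$, then $\ell\equiv\pm4$ or $\pm5$, and $z^{20}$ is among them. This is impossible since $3\kappa\geq39$.
\end{proof}

\begin{lemma}\label{lem:test}
Suppose $\cC(\fg,k)$ involves an elementary category $\cS$ and a prime $p\geq13$ ramifies in $\KK(\cS)$. Then $\cos(2\pi/p)\in\KK(\cS)$, or else $\cS\simeq\cC(F_4,4)$, which has rank $16$.
\end{lemma}

\begin{proof}
We have $\KK(\cS)\subset\mathbb{Q}(e^{\pi i/m\kappa})$, so $p\mid\kappa$. Also $\cC(\fg,k)$ is not weakly integral. These two facts rule out the exceptions in Sawin's theorem, so an $\cS$-component $\cP$ contains $\cC(\fg,k)_Q$. If the containment were proper, $\cC(\fg,k)_Q$ would be Tannakian by Lemma \ref{lem:comp}(a), and its graded extension $\cC(\fg,k)$ would be weakly integral. Hence $\cP=\cC(\fg,k)_Q$.

De-equivariantization changes the dimensions of simple objects by rational factors, so $\KK(\cP)=\KK(\cS^{\boxtimes n})=\KK(\cS)$. Now apply Lemma \ref{lem:field}. In the remaining case $\cP=\cC(F_4,4)$ is nondegenerate and simple, so $\cP\simeq\cS$.
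\end{proof}

\subsection{The Haagerup, Asaeda--Haagerup and extended Haagerup centers}

\begin{theorem}\label{th:exotic}
Let $\cZ$ be the Drinfeld center of an even part of the Haagerup, Asaeda--Haagerup or extended Haagerup subfactor. Then $\cZ$ is elementary and is not involved in any category of Lie type. In particular $\cZ$ is not equivalent to a Chern--Simons category, to $\rep(V)$ for any $V\in\mathfrak{V}$, or to a $\boxtimes$-factor of one of these.
\end{theorem}

\begin{proof}
Let $\delta$ be the least dimension of a simple object of $\cZ$ other than $\one$. We need only the following part of the published modular data.
\begin{center}\small
\begin{tabular}{l|c|c|c|c}
 & rank & $\sqrt{\dim(\cZ)}$ & $\delta$ & $\KK(\cZ)$\\\hline
Haagerup \cite{Izu,EG} & 12 & $\approx35.7$ & $\approx9.9$ & $\mathbb{Q}(\sqrt{13})$\\
Asaeda--Haagerup \cite{GI} & 22 & $\approx267.9$ & $\approx33.5$ & $\mathbb{Q}(\sqrt{17})$\\
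extended Haagerup \cite{GM} & 22 & $\approx570.2$ & $\approx48.4$ & cubic, conductor $13$
\end{tabular}
\end{center}
In each case $\dim(\cZ)$ is irrational. If $\cK\subset\cZ$ were a nontrivial proper subcategory, then $\cK'$ would be nontrivial too, and
\[
\dim(\cZ)=\dim(\cK)\dim(\cK')>\delta^4.
\]
The table shows this is false, so $\cZ$ is elementary.

Take $p=13,17,13$ in the three rows. Then $p$ ramifies in $\KK(\cZ)$, a field of degree at most $3$, while $\cos(2\pi/p)$ has degree $6$ or $8$. The rank of $\cZ$ is not $16$. By Lemma \ref{lem:test}, no $\cC(\fg,k)$ involves $\cZ$ or $\cZ^\rev$. The last assertion follows from Theorem \ref{th:main}.
\end{proof}

\subsection{Arbitrary conformal extensions}

For a set $\Sigma$ of pairs $(\fg,k)$, let $\mathfrak{M}(\Sigma)$ be the smallest class of nondegenerate braided fusion categories with the following properties. It contains the pointed ones and $\cC(\fg,k)$ for $(\fg,k)\in\Sigma$. It is closed under reversal, $\boxtimes$-products, $\boxtimes$-factors and gauging. It is closed under $\cC\mapsto\cC_A^0$ for \emph{every} connected \'etale algebra $A$. By \cite{FFRS}, these operations also account for rational commutants of arbitrary rational subalgebras.

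\begin{theorem}\label{th:all}
If a member of $\mathfrak{M}(\Sigma)$ involves an elementary category $\cS$, then there are a single pair $(\fg,k)\in\Sigma$ and a connected \'etale algebra $A\in\cC(\fg,k)$ such that $\cC(\fg,k)_A^0$ involves $\cS$ or $\cS^\rev$.
\end{theorem}

\begin{proof}
Say that $\cC$ \emph{avoids} $\cS$ if no $\cC_A^0$ involves $\cS$. Pointed categories avoid $\cS$, and the property clearly passes to categories of local modules and to $\boxtimes$-factors. Avoiding both $\cS$ and $\cS^\rev$ is preserved by reversal. It remains to treat products and gauging.

Let $A\in\cC_1\boxtimes\cC_2$ and $A_i:=A\cap\cC_i$. As an algebra in $(\cC_1)_{A_1}^0\boxtimes(\cC_2)_{A_2}^0$, $A$ meets both factors trivially \cite[Theorem 3.6]{DNO}. By Lemma \ref{lem:glue}(b), the product avoids $\cS$ if both $\cC_i$ do.

Now let $\cT\subset\cC$ be Tannakian with regular algebra $R$, suppose $\cC_R^0$ avoids $\cS$, and let $A\in\cC$ be connected \'etale. Put $A_1:=A\cap\cT'$ and $\cD:=\cC_{A_1}^0$. The image of $\cT$ in $\cD$ is a Tannakian subcategory $\cT_1=\rep(G_1)$; let $R_1$ be its regular algebra. The free $R_1$-module functor restricts to a fiber functor on $\cT$. So, viewing $R_1$ as an algebra in $\cC$, we have $R_1\cap\cT\cong R$. Hence $\cD_{R_1}^0\simeq(\cC_R^0)_{R_1}^0$ does not involve $\cS$. By Lemma \ref{lem:ops}(c), neither does $\cD$.

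As an algebra in $\cD$, $A$ satisfies $A\cap\cT_1'=\one$. Its image in $\cD_{G_1}$ is therefore a $G_1$-graded algebra $\bigoplus_gB_g$ with $B_1=\one$. The pairing $A\otimes A\to A\to\one$ is perfect, so the products $B_g\otimes B_{g^{-1}}\to\one$ are perfect pairings. Associativity on $B_g\otimes B_{g^{-1}}\otimes B_g$ then says that the identity of $B_g\otimes B_{g^{-1}}$ factors through $\one$. So each $B_g$ is zero or invertible.

Let $\cN\subset\cD$ be the preimage of the pointed part of $\cD_{G_1}$. It is integral and contains $A$, so $\cN_A^0$ is integral. Neither $\cN_A^0$ nor $\cN'\subset\cD$ involves $\cS$. By Lemma \ref{lem:inside}, $\cC_A^0\simeq\cD_A^0$ does not involve $\cS$.
\end{proof}

\begin{corollary}\label{cor:all}
Let $\cZ$ and $p\in\{13,17\}$ be as in Theorem \ref{th:exotic} and its proof. If $\cZ\in\mathfrak{M}(\Sigma)$, then $\Sigma$ contains a pair $(\fg,k)$ with $p\mid k+h^\vee$ for which some $\cC(\fg,k)_A^0$ is not of Lie type. Such an algebra $A$ is neither of Type D nor given by a conformal embedding of affine algebras.
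\end{corollary}

\begin{proof}
Take $(\fg,k)$ and $A$ from Theorem \ref{th:all}. Then $\KK(\cZ)\subset\KK(\cC(\fg,k))$ gives $p\mid\kappa$, and $\cC(\fg,k)_A^0$ is not of Lie type by Theorem \ref{th:exotic}. For the two kinds of algebra named, $\cC(\fg,k)_A^0$ is a Chern--Simons category.
\end{proof}

Gannon \cite{Gan} proved that for each $\fg$ only finitely many levels carry a connected \'etale algebra not of Type D. His tables show that $k+h^\vee$ is divisible by neither $13$ nor $17$ at these levels when $\fg$ has rank at most $2$ or is $\mathfrak{sl}_4$ or $\mathfrak{sl}_5$. So the three centers cannot be reached from these Lie algebras, or from sufficiently large levels of the others, even with arbitrary extensions.

\section{Observations, problems and questions}\label{sec:quest}

The proof of Theorem \ref{th:exotic} uses very little about $\cZ$. Consider a Haagerup--Izumi category for a group of odd order $n\geq3$ whose center is as computed in \cite{Izu,EG}. With $d=(n+\sqrt{n^2+4})/2$, the center has $\delta=nd$ and $\sqrt{\dim(\cZ)}=n(1+d^2)<\delta^2$, so it is elementary. Every prime factor of $n^2+4$ is congruent to $1$ modulo $4$, and so is $5$ or at least $13$. The conclusion of Theorem \ref{th:exotic} therefore holds unless $n^2+4$ is five times a square.

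The proof of Theorem \ref{th:double} applies without change to the module $L^{(y)}$ for any coweight $y$. When $\fg$ is simply laced and the level is $1$, every simple module has this form. If moreover $\fh=\bar{\fh}$, then every coset field of weight zero comes from spectral flow along a coweight of $\fg$ lying in $\ft_H$. So in this setting the intermediate conformal embeddings found in \cite{PSW} are the only source of maverick cosets.

By Theorem \ref{th:all}, a positive answer to the following question would extend Theorem \ref{th:exotic} to arbitrary conformal extensions. For the Haagerup center it is enough to answer it when $13\mid k+h^\vee$.

\begin{question}
Does $\cC(\fg,k)_A^0$ have Lie type for every connected \'etale algebra $A$?
\end{question}

Our elementary categories are nondegenerate, so they do not detect slightly degenerate building blocks such as $\cC(\mathfrak{sl}_2,4n+2)_Q$.

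\begin{problem}
Extend Lemma \ref{lem:comp} and Theorem \ref{th:main} to the $s$-simple categories of \cite{DNO}.
\end{problem}

\end{document}
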